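\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Nonlinear Landau damping without regularity for the 3D Vlasov--Poisson system near the Poisson equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove nonlinear Landau damping near $\mu(v)=\pi^{-2}(1+|v|^2)^{-2}$ for the unscreened Vlasov--Poisson system in $\R^3$, for perturbations that are only bounded and measurable. The data are dominated by $A\jb x^{-a}\jb v^{-a}$, with any $a>3$ and any amplitude $A$, and have to be small only in a Sobolev norm of arbitrarily negative order. The density decays like $t^{-3}$. The electric field decays like $t^{-2}$, and like $t^{-3}$ for neutral data with $a>4$. These rates are optimal. We also construct localized steady states which show that the remaining smallness assumption cannot be removed.
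\end{abstract}

\section{Introduction}
We consider the Vlasov--Poisson (VP) system for electrons in a uniform ion background,
\[
\partial_t\mathbf f+v\cdot\nabla_x\mathbf f+E\cdot\nabla_v\mathbf f=0,\qquad
E=\nabla\Delta^{-1}\Big(\int\mathbf f\,dv-1\Big),\qquad x,v\in\R^3 .
\]
Let $\mu(v)=\pi^{-2}(1+|v|^2)^{-2}$ be the Poisson equilibrium. For $f=\mathbf f-\mu$ the system reads
\begin{equation}\label{VP}
\begin{cases}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_v\mu=-E\cdot\nabla_vf,\\
E=\nabla\Delta^{-1}\rho,\quad \rho=\int f\,dv,\qquad f|_{t=0}=f_0 .
\end{cases}
\end{equation}

On the torus, Landau damping depends on regularity. Mouhot and Villani \cite{MV} proved it for analytic and Gevrey data, while plasma echoes \cite{Bed} and small BGK waves \cite{LZ} are obstructions in Sobolev spaces. In $\R^3$ dispersion weakens the echoes. For screened interactions, damping was proved in Sobolev spaces in \cite{BMM}, and the regularity was lowered in \cite{HNR,HNX}. Large quasi-neutral two-species distributions are treated, again with screening, in \cite{WXX}.

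Without screening, the first nonlinear result is due to Ionescu, Pausader, Wang and Widmayer \cite{IPWW}. They assume that $f_0$ and $\nabla_{x,v}f_0$, multiplied by $\jb v^{4.5}$, are small in $(L^1_x\cap L^\infty_x)L^\infty_v$, and prove scattering and $\|E(t)\|_\infty\lesssim\jb t^{-2+10^{-4}}$ for \eqref{VP}. Nguyen, Wei and Zhang \cite{NWZ} found a short proof for neutral data that are small in $C^2$ with the weight $\jb{x,v}^{10}$. They obtain $|E|\lesssim\jb{t,x}^{-3+\kappa_0}$ for small $\kappa_0>0$, together with bounds on two derivatives of $E$. Ionescu and Nguyen \cite{IN} have since treated the 2D Poisson equilibrium for small neutral $C^3$ data, and the Maxwellian in $\R^3$ is the subject of the recent preprint \cite{Max}.

We improve the theorems of \cite{NWZ,IPWW} in three respects.
\begin{itemize}
\item No regularity is required of $f_0$, not even continuity.
\item The amplitude of $f_0$ may be large. Smallness is needed only in the sense of distributions.
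\item The decay rates in time carry no loss.
\end{itemize}

By a \emph{solution} on a time interval we mean the following. The density $\rho$ is locally bounded in time with values in $L^{3/2}\cap L^\infty$. Then $E$ is bounded and log-Lipschitz, so that $\dot X=V$, $\dot V=E(t,X)$ has a unique, measure-preserving flow. We require that $\mu+f$ be transported by this flow and that $\rho=\int f\,dv$. Given $a>3$, put
\[
[f_0]=\|\jb x^a\jb v^af_0\|_{L^\infty},\qquad Q=\iint f_0\,dx\,dv,\qquad
\mathcal E(t)=\nabla\Delta^{-1}G(1+t),
\]
where $G(t,x)=\pi^{-2}t(t^2+|x|^2)^{-2}$ is the kernel of $e^{-t|\nabla|}$.

\begin{theorem}\label{main}
Let $a>3$, let $0<\theta\le1$ with $\theta<a-3$, and let $A,N>0$ be arbitrary. There are $\epsilon_0,C>0$ such that, if $f_0$ is measurable and
\begin{equation}\label{hyp}
[f_0]\le A,\qquad \|f_0\|_{H^{-N}(\R^6)}\le\epsilon_0,
\end{equation}
then \eqref{VP} has a unique global solution, and
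\begin{equation}\label{decay}
\|\rho(t)\|_\infty\le C[f_0]\jb t^{-3},\qquad
\|E(t)-Q\cos(t)\,\mathcal E(t)\|_\infty\le C[f_0]\jb t^{-2-\theta}.
\end{equation}
Moreover, $f(t,x+tv,v)$ converges to a limit $f_\infty$ in $L^q(\R^6)$ for $3<q<\infty$. The convergence is uniform if $f_0$ is continuous. If $f_0$ is Lipschitz, the uniform error is $O(t^{-\theta'})$ for every $\theta'<\theta$.
\end{theorem}

When $Q\ne0$, the field is therefore of exact order $t^{-2}$ along $t\in\pi\mathbb N$, and by Gauss's law the rate for $\rho$ is optimal too. When $Q=0$ and $a>4$, the choice $\theta=1$ gives $\|E(t)\|_\infty\le C[f_0]\jb t^{-3}$. We show in Section \ref{sec:end} that this is optimal whenever $\iint xf_0\,dx\,dv\neq0$.

The condition $a>3$ says exactly that the weight is integrable. The data of \cite{NWZ} are covered with $a=5$. So are large multiples of indicator functions of sufficiently small subsets of a ball, and the functions $\cos(nv_1)g(x,v)$ with $g$ bounded and compactly supported and $n$ large. We do not claim the spatial weights or the derivative bounds of \cite{NWZ} for such data.

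One would like to drop the second condition in \eqref{hyp} as well. This is impossible.

\begin{theorem}\label{steady}
For every sufficiently large $R$, the VP system has a smooth, positive, spherically symmetric steady state $\mu+f_R$ with $E\not\equiv0$ and
\[
|f_R(x,v)|\le CR^{-1/4}e^{-||x|-R|/2}\jb v^{-6},\qquad \|f_R\|_{H^{-2}(\R^6)}\le CR^{-1/2},
\]
where $C$ is independent of $R$.
\end{theorem}

Thus, for $3<a\le6$ and $N\ge2$, neither condition in \eqref{hyp} can be omitted, even for data that are small in $L^\infty$.

Our proof is Lagrangian, as in \cite{HNR,IPWW}, and uses the moment equations of \cite{NWZ}. The main nonlinear term is
\[
\int_0^t\!\!\int\big(E(s,X(s))-E(s,x-(t-s)v)\big)\cdot\nabla\mu(v)\,dv\,ds .
\]
In those works it is controlled because derivatives of $E$ decay faster than $E$. For rough data this mechanism is not available. We replace it by the observation that the deviation of $X(s)$ from a straight line is essentially an X-ray transform of the field. In $L^p_{x,v}$ it therefore gains a power of time, by the dual form of the velocity averaging lemma \cite{GLPS}. As a consequence, a weak bound on $\rho$ with a loss in time implies a strong bound with no loss, \emph{without any smallness}. Smallness is then needed only on a bounded time interval, where weak continuity of the flow provides it.

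\section{The density equation}
Fix $a$ and $\theta$. With $q'$ denoting the conjugate exponent of $q$, set
\[
\delta=\frac{\min(\theta,a-3-\theta)}{100},\quad \eta=\frac\delta{100},\quad k_0=1+\theta+\delta,\quad
\frac3p=1-\delta,\quad \frac3{p'}=2+\delta,\quad \frac3{q_0}=2+2\delta .
\]
We write $\|\cdot\|_q$ for the $L^q(\R^3)$ norm and use the amalgam spaces $\mathcal L^q$, with norm
\[
\|g\|_{(q)}=\|g^*\|_q,\qquad g^*(x)=\operatorname*{ess\,sup}_{|y-x|<1}|g(y)| .
\]
Any other fixed radius gives an equivalent norm. These norms are translation invariant, satisfy H\"older's inequality, and obey $\|g\|_{(r)}\lesssim\|g\|_{(q)}$ for $q\le r\le\infty$.

Let $\chi$ be a smooth, radial, nonincreasing cutoff, equal to $1$ on $B_1$ and to $0$ outside $B_2$. For $\lambda\in2^{\mathbb Z}$ let $P_\lambda$ have symbol $\chi(\xi/\lambda)-\chi(2\xi/\lambda)$. The kernel of $P_\lambda e^{-t|\nabla|}$ is $O(e^{-c\lambda t})$ in $L^1$, where $c>0$ may change from line to line. Bernstein's inequalities take the form
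\begin{equation}\label{bern}
\|P_\lambda g\|_{(r)}\lesssim\lambda^{3/q-3/r}\|P_\lambda g\|_q\quad(\lambda\le1,\ q\le r),\qquad
\|P_\lambda g\|_{(q)}\lesssim\jb\lambda^{3/q}\|P_\lambda g\|_q .
\end{equation}
When $(t,x,v)$ is given, we abbreviate
\[
y_s=x-(t-s)v,\qquad D=\partial_t+|\nabla|,\qquad L_v=|\nabla|-v\cdot\nabla .
\]

\subsection{Explicit and residual components}
As in \cite{NWZ}, we subtract the linear response of the background:
\begin{equation}\label{F}
F=f+\nabla\mu(v)\cdot W^0,\qquad W^0=\int_0^tE(s,y_s)\,ds,\qquad DF=L_vF-\dv_v(Ef).
\end{equation}
Let $S^k$ be the set of bounded $C^1$ functions $\psi(v)$ with $|\psi|+\jb v|\nabla\psi|\le\jb v^k$, and put $\mathbf R[\psi]=\int\psi F\,dv$. Since $\widehat\mu(\xi)=e^{-|\xi|}$, an integration by parts in $v$ gives
\begin{equation}\label{Gamma}
\int\nabla\mu\cdot W^0\,dv=\Gamma:=\int_0^t(t-s)e^{-(t-s)|\nabla|}\rho(s)\,ds .
\end{equation}
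Thus $\mathbf R[1]=\rho+\Gamma$. Let $\sigma=D\Gamma=\int_0^te^{-(t-s)|\nabla|}\rho(s)\,ds$, so that $D\sigma=\rho$. Our unknown is
\[
w=\rho+i\sigma-Qe^{it}G(1+t).
\]
It satisfies
\begin{equation}\label{weq}
(D-i)w=D\mathbf R[1],\qquad w(0)=\rho(0)-QG(1),\qquad
\IM w=\int_0^te^{-(t-s)|\nabla|}\RE w(s)\,ds .
\end{equation}
Put $B=\nabla\Delta^{-1}\sigma$ and $E_{re}+iB_{re}=\nabla\Delta^{-1}w$. Then
\[
E=Q\cos(t)\mathcal E+E_{re},\qquad B=Q\sin(t)\mathcal E+B_{re},\qquad E=DB,\qquad B(0)=0 .
\]
Along straight lines this gives
\begin{equation}\label{line}
E(s,y_s)=\frac d{ds}B(s,y_s)+(L_vB)(s,y_s),
\end{equation}
and the same identity holds for $E_{re},B_{re}$. The field
\[
\nabla\Delta^{-1}G(t,x)=\frac x{2\pi^2|x|^3}\Big(\arctan\frac{|x|}t-\frac{t|x|}{t^2+|x|^2}\Big)
\]
is homogeneous of degree $-2$ and smooth on $\{t\ge0\}\setminus\{0\}$. Hence
\begin{equation}\label{Ecal}
|\nabla_{t,x}^j\mathcal E|\lesssim\jb{t,x}^{-2-j},\qquad |\nabla|\mathcal E=-\partial_t\mathcal E .
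\end{equation}

\subsection{High and low frequencies}
For $\lambda>1$ we integrate \eqref{weq} directly:
\begin{equation}\label{high}
P_\lambda(w-\mathbf R[1])=-Qe^{it}P_\lambda G(1+t)+i\int_0^te^{(i-|\nabla|)(t-s)}P_\lambda\mathbf R[1](s)\,ds .
\end{equation}
For $\lambda\le1$ we separate the fast particles, which may be resonant, as in \cite{IPWW}. Put
\[
R_\lambda^{\rm f}=P_\lambda\int(1-\chi(\lambda v))F\,dv,\qquad
R_\lambda^j=P_\lambda\int\chi(\lambda v)L_v^jF\,dv\quad(0\le j\le3).
\]
By \eqref{F}, $DR_\lambda^j=R_\lambda^{j+1}+\mathcal F_\lambda^j$, where $\mathcal F_\lambda^j=P_\lambda\int\nabla_v(\chi(\lambda v)L_v^j)\cdot(Ef)\,dv$. It follows from \eqref{weq} that $\tilde w_\lambda=P_\lambda w-R_\lambda^{\rm f}-iR_\lambda^1-R_\lambda^2$ solves
\[
(D-i)\tilde w_\lambda=\mathcal S_\lambda:=iR_\lambda^{\rm f}-R_\lambda^3+\mathcal F_\lambda^0-i\mathcal F_\lambda^1-\mathcal F_\lambda^2 .
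\]
Therefore
\begin{equation}\label{low}
P_\lambda w=R_\lambda^{\rm f}+iR_\lambda^1+R_\lambda^2+e^{(i-|\nabla|)t}\tilde w_\lambda(0)+\mathcal D_\lambda^{\rm early}+\mathcal D_\lambda^{\rm late},
\end{equation}
where the last two terms are the parts $s\le\max(1,t/2)$ and $s>\max(1,t/2)$ of the integral $\int_0^te^{(i-|\nabla|)(t-s)}\mathcal S_\lambda(s)\,ds$.

If $|\alpha|\le j$ and $0\le k\le j$, then $\lambda^{j-k}\chi(\lambda v)v^\alpha$ is a bounded multiple of an element of $S^k$. The same is true of $\lambda^{-k}(1-\chi(\lambda v))$. So for $1\le q\le\infty$,
\begin{equation}\label{Rj}
\|R_\lambda^{\rm f}\|_{(q)}+\|R_\lambda^j\|_{(q)}\lesssim\lambda^k\sup_{\psi\in S^k}\|P_\lambda\mathbf R[\psi]\|_{(q)},\qquad0\le k\le j\le 3 .
\end{equation}
We also have
\begin{equation}\label{Fj}
\sum_{j=0}^2\|\mathcal F_\lambda^j\|_{(q)}\lesssim\lambda^2\|J\|_{(q)},\qquad J=|E|^2+|E|\int\jb v|f|\,dv .
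\end{equation}
Indeed, $\lambda\jb v\sim1$ when the derivative falls on the cutoff, and $\nabla_vL_v^2$ has size $\lambda^2\jb v$. The only other term is
\[
-P_\lambda\dv\int\chi(\lambda v)Ef\,dv=-P_\lambda\dv(E\rho)+P_\lambda\dv\int(1-\chi(\lambda v))Ef\,dv .
\]
Here we use $1-\chi(\lambda v)\le\lambda|v|$ and, as in \cite{NWZ}, $E\rho=\dv(E\otimes E)-\frac12\nabla|E|^2$.

\section{Norms and the bootstrap argument}
The bootstrap quantity is
\[
\mathcal N(t)=\max_{q\in\{p',p\}}\jb t^{3/q'-\eta}\|w(t)\|_{\mathcal X^q},\qquad
\|g\|_{\mathcal X^q}=\sup_\lambda\frac{\|P_\lambda g\|_{(q)}}{\min(\lambda^{\delta/2},\lambda^\eta)} .
\]
It allows a small loss in time, at low frequencies and at high frequencies. The next proposition recovers all three. The number $M_0$ in it need not be small.

\begin{proposition}\label{boot}
Let $f$ be a solution on $[0,T)$ with $M:=[f_0]+\sup_{t<T}\mathcal N(t)\le M_0$, and put $\Lambda=[f_0]+M^{3/2}$. Then for $t<T$ and $q_0\le q\le p$,
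\begin{equation}\label{strong}
\|\rho(t)\|_{(q)}+\sup_\lambda\,\max(1,\lambda^{-\delta})\|P_\lambda w(t)\|_{(q)}\lesssim\Lambda\jb t^{-3/q'},
\end{equation}
with a constant depending only on $a,\theta,M_0$. In particular, $\mathcal N(t)\lesssim\Lambda\jb t^{-\eta}$.
\end{proposition}

We derive it from the following bounds on the moments.

\begin{proposition}\label{mom}
In the setting of Proposition \ref{boot}, let $\psi\in S^k$ with $0\le k\le k_0$. Then
\[
\|\mathbf R[\psi](t)\|_{(q)}+\jb t^{1/2}\|J(t)\|_{(q)}\lesssim\Lambda\,t^{-3/q'},\qquad q_0\le q\le p .
\]
If $k\le\delta$, then also $\|\mathbf R[\psi](t)\|_{(q)}\lesssim\Lambda\jb t^{-3/q'}$.
\end{proposition}

\begin{proof}[Proof of global existence in Theorem \ref{main}]
Lemmas \ref{local} and \ref{stab} give a unique maximal solution. For $q\in\{p',p\}$, \eqref{bern} gives $\|P_\lambda g\|_{(q)}\lesssim\min(1,\lambda^\delta)\|g\|_{(q_0)}$. Together with interpolation between $L^{q_0}$ and $L^3$, this shows:
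\begin{equation}\label{compact}
\text{if $g_n$ is bounded in $\mathcal L^{q_0}$ and $\|P_\lambda g_n\|_3\to0$ for each $\lambda$, then $\|g_n\|_{\mathcal X^q}\to0$.}
\end{equation}
By Lemma \ref{local}, $\mathcal N$ is therefore finite and continuous.

We claim that, for $\epsilon_0$ small, the solution is global and $\mathcal N<1$. Suppose that this fails for a sequence with $[f_0^n]\le A$ and $f_0^n\to0$ in $H^{-N}$. Then $Q_n\to0$, and $\mathcal N_n(0)\to0$ by \eqref{compact}. By Proposition \ref{boot} with $M_0=A+1$ and Lemma \ref{local}, the solution continues as long as $\mathcal N_n\le1$. So there is a first time $T_n$ with $\mathcal N_n(T_n)=1$. Proposition \ref{boot} gives $1\lesssim\jb{T_n}^{-\eta}$, so the $T_n$ are bounded. It also bounds $\rho^n$ in $\mathcal L^{q_0}$ on $[0,T_n]$. Lemma \ref{stab}, with the zero solution as the limit, now shows that $E^n\to0$ in $L^3$ uniformly on $[0,T_n]$. Hence $\|P_\lambda w^n(T_n)\|_3\to0$ for each $\lambda$, and \eqref{compact} gives $\mathcal N_n(T_n)\to0$. This contradiction proves the claim.

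The continuous function $K(t)=\sup_{[0,t]}\mathcal N$ satisfies $K(0)\lesssim[f_0]$ and $K\lesssim[f_0]+K^{3/2}$. So $K\lesssim[f_0]$ if $[f_0]$ is below a fixed threshold. Above the threshold, $K\le1\lesssim[f_0]$. In both cases \eqref{strong} holds for all $t\geq0$ with $\Lambda\lesssim[f_0]$.
\end{proof}

The remaining assertions of Theorem \ref{main} are proved in Section \ref{sec:sharp}.

\begin{proof}[Proof of Proposition \ref{boot}, assuming Proposition \ref{mom}]
For $\lambda>1$, \eqref{high} gives
\[
\|P_\lambda(w-\mathbf R[1])\|_{(q)}\lesssim\Lambda\lambda^{-1}\jb t^{-3/q'} .
\]
This bounds both $P_\lambda w$ and $P_{>1}w$. Now let $\lambda\le1$. By \eqref{Rj} with $k=\delta$, the first three terms of \eqref{low} are $O(\Lambda\lambda^\delta\jb t^{-3/q'})$ in $\mathcal L^q$.

Since $\iint(|x|^\theta+\jb v^\theta)|f_0|\lesssim[f_0]$, the functions $P_\lambda(\rho(0)-Q\delta_0)$, $R^{\rm f}_\lambda(0)$, $R^1_\lambda(0)$ and $R^2_\lambda(0)$ are $O([f_0]\lambda^\theta)$ in $L^1$. Also $\|P_\lambda(\delta_0-G(1))\|_1\lesssim\lambda$. Hence
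\begin{equation}\label{init}
\|e^{-t|\nabla|}\tilde w_\lambda(0)\|_{(q)}\lesssim[f_0]\lambda^{\theta+3/q'}e^{-c\lambda t},\qquad1\le q\le\infty .
\end{equation}

By \eqref{Rj}, \eqref{Fj} and Proposition \ref{mom},
\[
\|\mathcal S_\lambda(s)\|_{(q)}\lesssim\Lambda(\lambda^{k_0}+\lambda^2\jb s^{-\delta})s^{-3/q'} .
\]
For the early part we use this with the exponent $q_0$, for which $3/q_0'=1-2\delta$, and then apply \eqref{bern}. The resulting factor $(\lambda\jb t)^{2\delta}$ is absorbed by the exponential. For the late part we use $\int e^{-c\lambda(t-s)}ds\lesssim\lambda^{-1}$. We obtain
\begin{align}
\|\mathcal D_\lambda^{\rm early}\|_{(q)}&\lesssim\Lambda(\lambda^{\theta+\delta}+\lambda\jb t^{-\delta})\lambda^{3/q'}e^{-c\lambda t},&&q_0\le q\le\infty,\label{early}\\
\|\mathcal D_\lambda^{\rm late}\|_{(q)}&\lesssim\Lambda(\lambda^{\theta+\delta}+\lambda\jb t^{-\delta})\jb t^{-3/q'},&&q_0\le q\le p.\label{late}
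\end{align}
This proves the bound on $P_\lambda w$. Summing over $\lambda\le1$ and adding $P_{>1}w$ and the explicit term gives the bound on $\rho$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mom}]
{\bf Step 1.} \textit{Bounds for the fields.}
Put $n_{\lambda,q}=\|P_\lambda\RE w\|_{(q)}+\jb\lambda\|P_\lambda\IM w\|_{(q)}$. The last identity in \eqref{weq} gains a factor $\lambda^{-1}$ for $\IM w$ when $\lambda>1$. With interpolation and \eqref{bern} we get, for $p'\le q\le p$,
\begin{equation}\label{n}
n_{\lambda,q}(t)\lesssim M\min(\lambda^{\delta/2},\lambda^\eta)\min(1,\lambda\jb t)^{3/p'-3/q}\jb t^{-3/q'+\eta}.
\end{equation}
If $2q_0\le q\le p$, then $3/p'-3/q\ge1$. For such $q$ and $\delta\le j\le1$, the following sum is dominated by $\lambda\sim\jb t^{-1}$:
\begin{equation}\label{sum}
\sum_\lambda\lambda^{-j}n_{\lambda,q}(t)\lesssim M\jb t^{j-3/q'-\delta/3}.
\end{equation}
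Use this with $j=1$, and also with $(j,q)=(\delta,p)$, noting that $\lambda^{-1}\|P_\lambda w\|_\infty\lesssim\lambda^{-\delta}n_{\lambda,p}$. For $2q_0\le q\le\infty$ we find
\begin{equation}\label{fields}
\|(E_{re},B_{re})\|_{(q)}\lesssim M\jb t^{-2+3/q-\delta/3},\qquad\|(E,B)\|_{(q)}\lesssim M\jb t^{-2+3/q}.
\end{equation}

Given a radius $r_0$, let $u(t,x)$ be a large constant times
\[
|Q|\jb{t,x}^{-3}+\sum_\lambda\sup_{B(x,r_0)}\Big\{\jb\lambda^{-2\eta}\big(|\nabla P_\lambda E_{re}|+\lambda|P_\lambda E_{re}|\big)+|\nabla P_\lambda B_{re}|+\big||\nabla|P_\lambda B_{re}\big|\Big\}.
\]
For bounded $h$ we have $\min(|h|,\lambda^{-1})\lesssim\jb\lambda^{-2\eta}|h|^{1-2\eta}$. Hence, for $|h|,|h'|\le r_0$,
\begin{equation}\label{u1}
|E(t,x+h)-E(t,x+h')|\le u(t,x)|h-h'|^{1-2\eta},\qquad|L_vB|\le\jb vu .
\end{equation}
By \eqref{n},
\begin{equation}\label{u2}
\|u(t)\|_{(q)}\lesssim M\jb t^{-3/q'+\eta},\qquad p'\le q\le p .
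\end{equation}

{\bf Step 2.} \textit{Uniform bounds for the characteristics.}
Fix $t$. Let $(X(s),V(s))$ be the characteristic with
\[
X(t)=x,\qquad V(t)=v+B(t,x).
\]
Thus $v$ plays the role of a canonical momentum. The shift removes the oscillating part of the velocity; compare \cite{Ng}. Define
\begin{align*}
Y_s&=X(s)-y_s=\int_s^t(\tau-s)E(\tau,X(\tau))\,d\tau-(t-s)B(t,x),\\
Y_s^0&=\int_s^t(\tau-s)E(\tau,y_\tau)\,d\tau-(t-s)B(t,x),\qquad U_s=\int_s^t(L_vB)(\tau,y_\tau)\,d\tau .
\end{align*}
By \eqref{line},
\begin{equation}\label{Y0}
Y_s^0=\int_s^t\big((\tau-s)L_vB-B\big)(\tau,y_\tau)\,d\tau,\qquad W^0=B(t,x)+U_0 .
\end{equation}

Let $\gamma(\tau)$ be either $X(\tau)$ or $y_\tau$, and let $d=\min_{s\le\tau\le t}\jb{\tau,\gamma(\tau)}\ge\jb s$. By \eqref{fields}, $|\dot\gamma-v|\lesssim1$. So $\gamma$ spends a time $O(L/\jb v)$ in $\{\jb{\tau,\gamma}\le L\}$, and
\begin{equation}\label{arc}
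\int_s^t\jb v\jb{\tau,\gamma(\tau)}^{-j}d\tau\lesssim d^{1-j},\qquad j>1 .
\end{equation}
(Estimates of this kind are also used in \cite{IN}.) Put $\phi(\tau)=(\tau-s)\mathcal E(\tau,\gamma(\tau))$. By \eqref{Ecal} and \eqref{arc},
\begin{equation}\label{osc}
\int_s^t\cos(\tau)\phi\,d\tau-\sin(t)\phi(t)=-\int_s^t\sin(\tau)\phi'\,d\tau=O(d^{-1}).
\end{equation}
Up to the factor $Q$, this is the explicit part of $Y_s$ or $Y_s^0$. The residual parts are bounded directly by \eqref{fields}. Hence
\[
|Y_s|+|Y_s^0|\lesssim M\jb s^{-\delta/3}.
\]
We fix $r_0=r_0(M_0)$ larger than this bound. Then \eqref{u1} gives
\begin{equation}\label{YY}
|Y_s-Y_s^0|\lesssim\int_s^t\jb\tau^{1-3\delta/10}u(\tau,y_\tau)\,d\tau .
\end{equation}

{\bf Step 3.} \textit{Averaged bounds for the characteristics.}
For a function $Z(x,v)$ put $\|Z\|_{\#,q}=\big\|\jb v^{-7/4}\|Z(\cdot,v)\|_{(q)}\big\|_{L^q_v}$. We claim that
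\begin{equation}\label{gain}
\|Y_s\|_{\#,q}+\|U_s\|_{\#,q}\lesssim M\jb s^{-1+3/q-\delta/4},\qquad3\le q\le p .
\end{equation}
The difference $Y_s-Y^0_s$ obeys this bound by \eqref{YY} and \eqref{u2}. So does $\int_s^tB_{re}(\tau,y_\tau)\,d\tau$, by \eqref{fields}.

Next, $L_vB_{re}$ is a combination, with coefficients $O(\jb v)$, of smooth homogeneous multipliers of order zero applied to $\IM w$. Let $I=[s,t]\cap\{S\le\jb\tau\le2S\}$. Lemma \ref{xray}, the second inequality in \eqref{bern}, and \eqref{n} summed as in \eqref{sum} with $j=1/q$ give
\[
\Big\|\int_I(\tau-s)(L_vB_{re})(\tau,y_\tau)\,d\tau\Big\|_{\#,q}
\lesssim S^{2-1/q}\sum_\lambda\lambda^{-1/q}\sup_In_{\lambda,q}\lesssim MS^{-1+3/q-\delta/3}.
\]
This is summable over dyadic $S\gtrsim\jb s$. The residual part of $U_s$ is handled in the same way.

It remains to treat the explicit parts. For $\gamma(\tau)=y_\tau$ we have $|\phi''|\lesssim\jb v^2\jb{\tau,y_\tau}^{-3}$, so a second integration by parts bounds \eqref{osc} by $O(\jb vd^{-2})$. The explicit part of $Y^0_s$ is therefore $O(M\jb v^{1/3}d^{-4/3})$. That of $U_s$ is $O(Md^{-2})$, by \eqref{Ecal} and \eqref{arc}. For fixed $v$, the set $\{x:d\le L\}$ is empty if $L<\jb s$, and otherwise lies in a tube of volume $O(\jb vL^3)$. Since $d$ is $1$-Lipschitz in $x$,
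\[
\|d^{-4/3}\|_{(q)}\lesssim\jb v^{1/q}\jb s^{-4/3+3/q}.
\]
As $\jb v^{-7/4+2/3}\in L^q$, the claim \eqref{gain} follows.

Put $Z_s=|Y_s|^{1-2\eta}+|U_s|$. Applying \eqref{gain} with $q=p(1-2\eta)>3$ and with $q=p$, we get
\begin{equation}\label{Z}
\|Z_s\|_{\#,p}\lesssim M^{1/2}\jb s^{-1+3/p-\delta/5}.
\end{equation}

{\bf Step 4.} \textit{Pointwise reduction of the moments.}
In this step $\psi\in S^k$ with any $0\le k\le2+\delta$. With $W=\int_0^tE(s,X(s))\,ds$ and $B=B(t,x)$,
\[
f(t,x,v+B)=f_0(x-tv+Y_0,\,v+B-W)+\mu(v+B-W)-\mu(v+B).
\]
The quantities $Y_0$, $B$, $W$, $W^0$ are bounded. We shift $v$ by $B$ in $\int\psi f\,dv$ and apply Taylor's formula, using $|\nabla^j\mu|\lesssim\jb v^{-4-j}$. This gives
\begin{equation}\label{red}
\Big|\mathbf R[\psi]+\int\psi\nabla\mu\cdot(W-W^0)\,dv\Big|\lesssim\mathcal I_k+\mathcal W+|B|^2,
\end{equation}
where
\[
\mathcal I_k=[f_0]\int\jb{x-tv}^{-a}\jb v^{k-a}dv,\qquad\mathcal W=\int\jb v^{-4+\delta}|W|^2dv .
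\]
The same shift and the Cauchy--Schwarz inequality give
\begin{equation}\label{J}
J\lesssim|E|^2+|E|\big(\mathcal I_1+\mathcal W^{1/2}\big).
\end{equation}
By \eqref{u1},
\[
|W-W^0|\le\int_0^tu(s,y_s)|Y_s|^{1-2\eta}ds,\qquad|U_0|^2\le2\jb v\int_0^tu(s,y_s)|U_s|\,ds .
\]
Since $W=B+U_0+(W-W^0)$, we conclude that
\begin{equation}\label{T}
\mathcal W\lesssim\mathcal T+|B|^2,\qquad|\mathbf R[\psi]|\lesssim\mathcal I_k+\mathcal T+|B|^2,\qquad
\mathcal T:=\int_0^t\!\!\int\frac{u(s,y_s)}{\jb v^{6/5}}\,\frac{Z_s}{\jb v^{7/4}}\,dv\,ds .
\end{equation}

{\bf Step 5.} \textit{Estimates of $\mathcal I_k$ and $\mathcal T$.}
The function $\mathcal I_k$ is the convolution of $[f_0]\jb x^{-a}$ with $t^{-3}\jb{x/t}^{k-a}$, and $\mathcal I_k^*\lesssim\mathcal I_k$. Since $a-k_0>3/q_0$, Young's inequality gives $\|\mathcal I_k\|_{(q)}\lesssim[f_0]t^{-3/q'}$ for $k\le k_0$. If $k\le\delta$, the second factor is bounded in $L^1$, so also $\|\mathcal I_k\|_{(q)}\lesssim[f_0]$.

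The function $\mathcal T^*$ is bounded by the integral in \eqref{T} with $u,Z_s$ replaced by $u^*,Z_s^*$, the star acting in $x$. H\"older's inequality in $v$, Lemma \ref{lines}(a), \eqref{u2} and \eqref{Z} give
\[
\|\mathcal T\|_{(p)}\lesssim M^{3/2}\jb t^{-3/p'}\int_0^t\jb s^{-1-\delta/6}\Big(\frac{\jb t}{t-s}\Big)^{1-\delta}ds\lesssim M^{3/2}\jb t^{-3/p'} .
\]
For the exponent $q_0$, put $H(y,v)=\jb v^{-6/5-7/4}Z_s^*(y+(t-s)v,v)$. The inner integral is
\[
(t-s)^{-3}\int u^*(s,y)H\Big(y,\frac{x-y}{t-s}\Big)dy .
\]
By the inequalities of Minkowski and H\"older, its $L^{q_0}_x$ norm is at most
\[
(t-s)^{-3/q_0'}\|u(s)\|_{(p')}\|H\|_{L^p_yL^{q_0}_v}\lesssim(t-s)^{-1+2\delta}\|u(s)\|_{(p')}\|Z_s\|_{\#,p},
\]
where we used $3/q_0-3/p=1+3\delta<6/5$. Therefore
\[
\|\mathcal T\|_{(q_0)}\lesssim M^{3/2}\int_0^t(t-s)^{-1+2\delta}\jb s^{-1-\delta/6}ds\lesssim M^{3/2}\jb t^{-3/q_0'} .
\]
By interpolation, $\|\mathcal T\|_{(q)}\lesssim M^{3/2}\jb t^{-3/q'}$ for $q_0\le q\le p$. Finally, $\|(E,B)\|_{(2q)}^2\lesssim M^2\jb t^{-1-3/q'}$ by \eqref{fields}. The proposition now follows from \eqref{J} and \eqref{T}.
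\end{proof}

\section{Sharp decay and scattering}\label{sec:sharp}
In this section $f$ is the global solution constructed above. Every bound on $\rho$, $E$ or the moments contains at least one factor $[f_0]$, which we suppress. Put $\beta=\delta/2$. Repeating Step 1 with \eqref{strong} in place of the bound on $\mathcal N$, we get
\begin{equation}\label{u3}
\|u(t)\|_{(q)}\lesssim\jb t^{-3/q'}\qquad(p'\le q\le p).
\end{equation}
In the same way, using the factor $\jb\lambda$ in $n_{\lambda,q}$, each $g\in\{\nabla B,\,|\nabla|B,\,B/\jb t\}$ satisfies
\begin{equation}\label{g}
\|g(t)\|_p+\sup_{h\ne0}|h|^{-\beta}\|g(t,\cdot+h)-g(t)\|_p\lesssim\jb t^{-3/p'} .
\end{equation}

\subsection{Uniform bounds for the moments}
The gain of Step 3 is not available in $L^\infty$. To avoid a logarithmic loss we estimate increments of the moments.

\begin{proposition}\label{inf}
For $t\ge1$, $h\in\R^3$ and $\psi\in S^{2+\delta}$,
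\[
\|\mathbf R[\psi](t,\cdot+h)-\mathbf R[\psi](t)\|_\infty\lesssim t^{-3}\jb h^{\delta/4},\qquad\|J(t)\|_\infty\lesssim t^{-7/2}.
\]
\end{proposition}

\begin{proof}
{\bf Step 1.} \textit{Error terms.}
Let $m(s)=t^{-3}\jb s^{-1}(t/(t-s))^{1-\delta}$. By Lemma \ref{lines}(a), if $\|g\|_q\lesssim\jb s^{-3/q'}$ for $q=p',p$, then for every $x$ and every function $Z(v)$,
\begin{equation}\label{pair}
\int\jb v^{-6/5}|g(y_s)Z(v)|\,dv\lesssim m(s)\,|Z|_s,\qquad|Z|_s:=\jb s\,(t/\jb s)^{3/p}\|Z\|_{L^p_v}.
\end{equation}
We have $\mathcal I_{2+\delta}\lesssim t^{-3}$ and $|B|^2\lesssim t^{-4}$. Since $|W|\lesssim|B|+\jb v\int_0^tu(s,y_s)\,ds$, the bounds \eqref{u3}, \eqref{pair} and Lemma \ref{lines}(b) with $b=-1$ give
\[
\mathcal W\lesssim t^{-4}+\int_0^t\!\!\int\jb v^{-2+\delta}u(s,y_s)\int_s^tu(\tau,y_\tau)\,d\tau\,dv\,ds
\lesssim t^{-4}+\int_0^t\frac{m(s)}{\jb s}\,ds\lesssim t^{-3}.
\]
With \eqref{J}, this proves the bound on $J$. It also shows that the right side of \eqref{red} is $O(t^{-3})$.

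By \eqref{YY} and Lemma \ref{lines}(b) with $q=p(1-2\eta)$ and $b=-3\delta/10$, we have $\big||Y_s-Y_s^0|^{1-2\eta}\big|_s\lesssim\jb s^{-\delta/4}$. By \eqref{u1} and \eqref{pair}, replacing $Y_s$ by $Y_s^0$ on the left side of \eqref{red} therefore costs $O(t^{-3})$. It remains to bound the increments of $\int_0^t\mathcal B_s[E(s)]\,ds$, where
\[
\mathcal B_s[H](x)=\int\Psi(v)\cdot\big(H(y_s+Y_s^0(x,v))-H(y_s)\big)\,dv,\qquad\Psi=\psi\nabla\mu .
\]
Note that $|\Psi|+|\nabla\Psi|\lesssim\jb v^{-3+\delta}$.

{\bf Step 2.} \textit{A translation estimate.}
Call $H$ admissible if $\|\nabla H\|_{(q)}\lesssim\jb s^{-3/q'}$ for $q=p',p$. By \eqref{Y0}, \eqref{g} and Lemma \ref{lines}(b), $|\jb v^{-1}Y_s^0|_s\lesssim1$. So for admissible $H$,
\begin{equation}\label{B0}
|\mathcal B_s[H]|\lesssim m(s).
\end{equation}
Let $h\in\R^3$, $|\zeta|\le1$ and $\ell_\tau=h-(t-\tau)\zeta$. The substitution $v\mapsto v+\zeta$ gives
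\[
\mathcal B_s[H](x+h)=\int\Psi(v+\zeta)\cdot\big(H(y_s+\ell_s+Y_s^0(x+h,v+\zeta))-H(y_s+\ell_s)\big)\,dv .
\]
In \eqref{Y0}, passing from $(x,v)$ to $(x+h,v+\zeta)$ translates $y_\tau$ by $\ell_\tau$ and changes $L_v$ by $-\zeta\cdot\nabla$. Suppose that $|\ell_\tau|^\beta+|\zeta|\le\kappa\jb\tau^b$ on $[s,t]$, with $b\in\{0,\beta\}$. Then \eqref{g} and Lemma \ref{lines}(b) give
\[
\big|\jb v^{-1}\big(Y_s^0(x+h,v+\zeta)-Y_s^0(x,v)\big)\big|_s\lesssim\kappa\jb s^b .
\]
By \eqref{pair},
\begin{equation}\label{shift}
\big|\mathcal B_s[H](x+h)-\mathcal B_s[H(\cdot+\ell_s)](x)\big|\lesssim\kappa\jb s^bm(s).
\end{equation}

{\bf Step 3.} \textit{Summation.}
Write $E(s)=\sum_{\nu\ge1}E_\nu$, with $E_1=P_{\le1}E(s)$ and $E_\nu=P_\nu E(s)$ for dyadic $\nu>1$. Each piece is admissible, uniformly in $\nu$, by \eqref{strong} and the Calder\'on--Zygmund inequality. For $\nu>1$ the symbol $\sum_j|e^{i\xi_j/\nu}-1|^2$ does not vanish on the support of $P_\nu$. Hence
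\[
E_\nu=\sum_{j=1}^3\big(H_j(\cdot+e_j/\nu)-H_j\big)
\]
with admissible $H_j$. Apply \eqref{shift} with $h=0$, $\zeta=-e_j/(\nu(t-s))$ and $b=0$, or apply \eqref{B0} if $|\zeta|>1$ or $\nu=1$. For all $\nu\ge1$ this gives
\begin{equation}\label{B1}
|\mathcal B_s[E_\nu]|\lesssim\nu^{-\beta}\Big(\frac t{t-s}\Big)^\beta m(s).
\end{equation}
Since $\beta<\delta$, the times $s\ge t/2$ contribute $O(t^{-3})$.

For $s\le t/2$, take $\zeta=h/(t-s)$. Then $\ell_s=0$ and $|\ell_\tau|\le2\tau|h|/t$. By \eqref{shift} with $b=\beta$, or by \eqref{B0} if $|\zeta|>1$,
\[
|\mathcal B_s[E_\nu](x+h)-\mathcal B_s[E_\nu](x)|\lesssim(\jb s|h|/t)^\beta m(s).
\]
Taking the geometric mean with \eqref{B1}, we bound the contribution of $s\le t/2$ to the increment by
\[
t^{-3}\sum_{\nu\ge1}\nu^{-\delta/4}\int_0^{t/2}\Big(\frac{\jb s|h|}t\Big)^{\delta/4}\frac{ds}{\jb s}\lesssim t^{-3}|h|^{\delta/4}.\qedhere
\]
\end{proof}

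\subsection{End of the proof of Theorem \ref{main}}\label{sec:end}
{\bf Decay.} By \eqref{strong} and \eqref{fields} we may assume $t\ge2$. The kernels of $P_\lambda$ and $P_{>1}$ have mean zero, so Proposition \ref{inf} gives
\[
\|P_\lambda\mathbf R[\psi]\|_\infty\lesssim(1+\lambda^{-\delta/4})t^{-3},\qquad\|P_{>1}\mathbf R[1]\|_\infty\lesssim t^{-3}.
\]
By \eqref{high}, $P_{>1}\rho$ and $P_{>1}E_{re}$ are $O(t^{-3})$. For $\lambda\le1$ and $t/2\le s\le t$, \eqref{Rj} and \eqref{Fj} give
\[
\|R_\lambda^{\rm f}(t)\|_\infty+\|R_\lambda^2(t)\|_\infty\lesssim\lambda^{2-\delta/4}t^{-3},\qquad
\|\mathcal S_\lambda(s)\|_\infty\lesssim\lambda^{2+3\delta/4}t^{-3}+\lambda^2t^{-7/2}.
\]
The time integration in $\mathcal D_\lambda^{\rm late}$ costs $\min(\lambda^{-1},t)$. Take the real part of \eqref{low}, which removes $iR_\lambda^1$, and use \eqref{init} and \eqref{early}. We get
\[
\|P_\lambda\RE w(t)\|_\infty\lesssim\lambda^{1+\delta/2}t^{-3}+\lambda^{3+\theta}e^{-c\lambda t}.
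\]
Summing over $\lambda\le1$ with the weights $1$ and $\lambda^{-1}$ proves \eqref{decay}.

\medskip\noindent
{\bf Scattering.} Let $X^t(s)$ be the trajectory with position $x+tv$ and velocity $v$ at time $t$, and let $\Phi_t(x,v)=(X^t(0),\dot X^t(0))$. Then
\[
f(t,x+tv,v)=f_0\circ\Phi_t+\big(\mu(\dot X^t(0))-\mu(v)\big).
\]
The map $\Phi_t$ preserves measure. By \eqref{decay} and \eqref{osc}, $\Phi_t-\mathrm{id}$ is uniformly bounded. By the same estimates, for $t'>t\ge3$ the difference $z=X^{t'}-X^t$ satisfies $|z(t)|+t|\dot z(t)|\lesssim t^{-\theta}$. (For $\dot z$, integrate by parts as in \eqref{osc}, without the factor $\tau-s$.)

Let $L=\log t$. The log-Lipschitz estimate and the bound $\|\rho(s)\|_{(p)}\lesssim\jb s^{-2-\delta}$ give $|\ddot z|\lesssim L\jb s^{-2-\delta}(|z|+t^{-1})$ on $[0,t]$. We weight position and velocity differently, as in \cite{Iac}. For $0<\epsilon\le\delta/2$, the function
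\[
e(s)=|z|+t^{-1}+L^{-1/2}(1+s)^{1+\epsilon}|\dot z|
\]
satisfies $-e'\lesssim L^{1/2}(1+s)^{-1-\epsilon}e$. Hence
\[
\|\Phi_{t'}-\Phi_t\|_\infty\lesssim t^{-\theta+\epsilon}e^{C\sqrt{\log t}}.
\]
This proves the assertions for continuous and for Lipschitz $f_0$.

In general, approximating $f_0$ by continuous compactly supported functions shows that $f_0\circ\Phi_t$ is Cauchy in $L^q$ for $q<\infty$. The term $\mu(\dot X^t(0))-\mu(v)$ converges uniformly. Its $L^q$ norm is $O(\int_0^\infty\|E(s)\|_q\,ds)$, which is finite for every $q>3$ by \eqref{fields}. By interpolation it converges in these spaces. Theorem \ref{main} is proved.\qed

\medskip\noindent
{\bf Optimality for neutral data.} Suppose that $\theta=1$, $Q=0$ and $\mathbf d=\iint xf_0\,dx\,dv\ne0$. Let $t\in2\pi\mathbb N$ and $1\le\lambda t<2$. Since $1+\delta<a-3$, we have $\RE\tilde w_\lambda(0)=-\mathbf d\cdot\nabla P_\lambda\delta_0+O(\lambda^{1+\delta})$ in $L^1$. The other terms in the real part of \eqref{low} are $O(t^{-1-\delta-3/p'})$ in $L^p$, by \eqref{Rj}, Proposition \ref{mom}, \eqref{early} and \eqref{late}. By \eqref{bern},
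\[
\|P_\lambda\rho(t)+\mathbf d\cdot\nabla P_\lambda G(t)\|_\infty\lesssim t^{-4-\delta}.
\]
By scaling, $\|\mathbf d\cdot\nabla P_\lambda G(t)\|_\infty\gtrsim|\mathbf d|t^{-4}$. Hence $\|E(t)\|_\infty\gtrsim\lambda^{-1}\|P_\lambda\rho(t)\|_\infty\gtrsim|\mathbf d|t^{-3}$ for all large such $t$.

\section{Localized steady states}
Following Bernstein, Greene and Kruskal \cite{BGK}, we prescribe the potential and solve for the trapped particles. Ng and Bhattacharjee \cite{NB} showed that dependence on the angular momentum allows localized potentials in three dimensions. We need the perturbation itself to be localized in $x$, uniformly in $v$, so we confine that dependence to particles trapped in a spherical shell. The invariants we use are of Osipkov--Merritt type \cite{Mer}.

\begin{proof}[Proof of Theorem \ref{steady}]
Put $\varepsilon=R^{-3/2}$, $r=|x|$ and $s=r-R$. We look for a radial $\varphi>0$ and a function $H$, constant along the characteristics of $E=\nabla\varphi$, and set
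\[
\mu+f_R=\pi^{-2}(1+|v|^2-2\varphi)^{-2}+H .
\]
The Poisson equation becomes
\begin{equation}\label{poisson}
\Delta\varphi=\mathfrak n(\varphi)+\int H\,dv,\qquad\mathfrak n(y)=(1-2y)^{-1/2}-1 .
\end{equation}

{\bf Step 1.} \textit{The potential.}
On $[0,\varepsilon]$ we have $y\le\mathfrak n(y)\le m^2y$ with $m=1+O(\varepsilon)$. Let
\[
\phi_m=\frac{R\sinh(mr)}{r\sinh(mR)}\quad(r\le R),\qquad\phi_m=\frac Rre^{-ms}\quad(r\ge R).
\]
On each side of the sphere $r=R$, the functions $\varepsilon\phi_m\le\varepsilon\phi_1$ are a subsolution and a supersolution of $\Delta\varphi=\mathfrak n(\varphi)$. So there is a radial solution $\varepsilon\Psi_0(s)$ between them on $\{r\ne R\}$. It satisfies $\Psi_0\lesssim e^{-|s|/2}$. By the barriers and the radial equation, $\Psi_0\to e^{-|s|}$ in $C^\infty_{loc}(\R\setminus\{0\})$ as $R\to\infty$. Set
\[
\varphi=\varepsilon\Psi(s),\qquad\Psi=\chi(4s)(1-s^2)+(1-\chi(4s))\Psi_0 .
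\]
Since $1-s^2\ge e^{-|s|}$ for $|s|\le1/2$, the limit of $\Psi$ has $s\Psi'<0$ for $s\ne0$. For large $R$ the same holds for $\Psi$ on $0<|s|\le2$. Thus $z=\operatorname{sgn}(s)\sqrt{1-\Psi}$ is a smooth coordinate on $[-2,2]$, with bounds uniform in $R$. Moreover $\Delta\varphi-\mathfrak n(\varphi)=\varepsilon g(s)$, where $g$ is supported in $|s|\le1/2$ and is bounded in every $C^j$, uniformly in $R$. For large $R$ we have $\Psi>1/2$ on $|s|\le1/2$, and $\Psi<2/5$ on $1\le|s|\le2$.

{\bf Step 2.} \textit{The trapped particles.}
For $j=1,2$ let $R_j=R+2+j$ and $\alpha_j=R(1-r^2/R_j^2)$. Then $\alpha_j\to2(2+j-s)$ smoothly on $[-2,2]$. With $v_r$ and $v_\perp$ the radial and tangential velocities, the quantities
\[
I_j=\varphi-\frac{|v|^2}2+\frac{|x\times v|^2}{2R_j^2}=\varphi-\frac{v_r^2}2-\frac{\alpha_j|v_\perp|^2}{2R}
\]
are conserved. For smooth functions $h_j$ vanishing on $(-\infty,1/2]$, put
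\[
H=R^{-1/4}\,\mathbf 1_{\{|s|<2\}}\sum_{j=1,2}h_j(I_j/\varepsilon).
\]
This function vanishes for $|s|\ge1$, so it is smooth and constant along characteristics. It is supported in $|v|\le1$ for large $R$. Rescaling $v_r$ by $\varepsilon^{1/2}$ and $v_\perp$ by $(R\varepsilon/\alpha_j)^{1/2}$, we find for $|s|<2$
\[
\int H\,dv=\varepsilon\sum_j\frac{n_j(\Psi)}{\alpha_j},\qquad n_j(y)=4\sqrt2\,\pi\int_{-\infty}^yh_j(\xi)\sqrt{y-\xi}\,d\xi .
\]

So \eqref{poisson} reads $n_1(\Psi)+b\,n_2(\Psi)=P$, where $b=\alpha_1/\alpha_2$ and $P=\alpha_1g$. Since $b\to(3-s)/(4-s)$, the derivative of $b$ is bounded away from zero. Regarding $b$ and $P$ as functions of $z$, define
\[
n_2=\frac{P(z)-P(-z)}{b(z)-b(-z)},\qquad n_1=P-b\,n_2,\qquad z^2\le3/5 .
\]
Both functions are smooth and even in $z$, and vanish where $\Psi\le1/2$. They are therefore smooth functions of $\Psi=1-z^2$, with uniform bounds, and we extend them by zero to $(-\infty,1]$. Abel's inversion formula
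\[
h_j(y)=\frac1{2\sqrt2\,\pi^2}\int_{-\infty}^y\frac{n_j''(\xi)}{\sqrt{y-\xi}}\,d\xi,\qquad y\le1,
\]
gives smooth, uniformly bounded $h_j$ with the required support. Thus \eqref{poisson} holds.

{\bf Step 3.} \textit{The estimates.}
We have $|H|\lesssim R^{-1/4}$, with support in $|s|\le1$, $|v|\le1$. So $\mu+f_R>0$ for large $R$. The pointwise bound follows from $|f_R|\lesssim\varphi\jb v^{-6}+|H|$. Also $\int|f_R|\,dv\lesssim\varepsilon e^{-|s|/2}$. By the Sobolev embedding in $v$,
\[
\|f_R\|_{H^{-2}}\lesssim\|f_R\|_{L^2_xL^1_v}\lesssim\varepsilon R=R^{-1/2}.
\]
Finally, $\varphi$ and $\rho=\Delta\varphi$ decay exponentially, so $\nabla\Delta^{-1}\rho=\nabla\varphi\not\equiv0$.
\end{proof}

\section{Appendix}
This appendix contains the integral estimates and the local theory used above.

\begin{lemma}[X-ray estimate]\label{xray}
If $I$ is a bounded interval and $3\le q<\infty$, then
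\[
\Big\|\jb v^{-3/4}\int_IP_\lambda g(\tau,y_\tau)\,d\tau\Big\|_{L^q_{x,v}}\lesssim\lambda^{-1/q}|I|^{1-1/q}\sup_{\tau\in I}\|P_\lambda g(\tau)\|_q .
\]
\end{lemma}
\begin{proof}
Let $Tg=\int_I\tilde P_\lambda g(\tau,x+\tau v)\,d\tau$, where $\tilde P_\lambda=P_{\lambda/2}+P_\lambda+P_{2\lambda}$. The Fourier transform of $Tg$ in $x$ is $\hat g(-\xi\cdot v,\xi)$, where $\hat g$ is the space-time transform of $\mathbf 1_I\tilde P_\lambda g$. The integrals of $\jb v^{-9/4}$ over planes are uniformly bounded, so
\[
\iint|Tg|^2\jb v^{-9/4}dx\,dv\lesssim\iint|\xi|^{-1}|\hat g(\omega,\xi)|^2d\omega\,d\xi\lesssim\lambda^{-1}\|g\|^2_{L^2(I\times\R^3)} .
\]
Also $\|Tg\|_\infty\lesssim|I|\|g\|_\infty$. By interpolation, $T$ has norm $O(\lambda^{-1/q}|I|^{1-2/q})$ from $L^q(I\times\R^3)$ to $L^q(\jb v^{-9/4}dx\,dv)$. Apply this to $P_\lambda g$ and translate $x$ by $tv$.
\end{proof}

\begin{lemma}[Integrals over the lines through a point]\label{lines}
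The following bounds hold uniformly in $x$ and $0\le s<t$.

(a) If $\|g\|_q\le\jb s^{-3/q'}$ for $q=p',p$, then
\[
\|\jb v^{-6/5}g(y_s)\|_{L^{p'}_v}\lesssim\jb t^{-3/p'}\jb s^{-3/p}\Big(\frac{\jb t}{t-s}\Big)^{1-\delta}.
\]

(b) If $t\ge1$, $3<q<\infty$, $b<1-3/q$ and $\|g(\tau)\|_q\le\jb\tau^{1+b-3/q'}$, then
\[
\Big\|\int_s^t|g(\tau,y_\tau)|\,d\tau\Big\|_{L^q_v}\lesssim(\jb s/t)^{3/q}\jb s^{b-1}.
\]
\end{lemma}
\begin{proof}
We use $\|g(y_s)\|_{L^q_v}=(t-s)^{-3/q}\|g\|_q$. In (a), take $q=p'$ if $t\ge2$ and $s\le t/2$. Otherwise $\jb s\sim\jb t$, and we take $q=p$ and use H\"older's inequality, which is possible because $3/p'-3/p<6/5$. In (b), the left side is at most $\int_s^t(t-\tau)^{-3/q}\jb\tau^{-2+b+3/q}d\tau$, and we split this integral at $t/2$.
\end{proof}

\begin{lemma}[Local existence]\label{local}
If $[f_0]<\infty$, there is a solution on some interval $[0,T)$ whose density is locally bounded in $\mathcal L^{q_0}$. It extends beyond $T<\infty$ if $\sup_{t<T}\|\rho(t)\|_{(q_0)}<\infty$. Each $P_\lambda\rho$ is continuous in time with values in $L^3$.
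\end{lemma}
\begin{proof}
Given $\rho\in L^\infty_t\mathcal L^{q_0}$, transport $\mu+f_0$ by the flow of $E=\nabla\Delta^{-1}\rho$, call the result $\mu+f$, and put $\Theta\rho=\int f\,dv$. Let $m(t)=t+\int_0^t\|\rho\|_{(q_0)}$. Constants may depend on $[f_0]$ and on an upper bound for $m(t)$. The characteristics stay within a bounded distance $r_0$ of free motion, so
\[
|f+\nabla\mu\cdot W^0|\lesssim\jb{x-tv}^{-a}\jb v^{-a}+\jb v^{-5}\int_0^t\operatorname*{osc}_{B(y_s,r_0)}E(s)\,ds+\jb v^{-6}|W^0|^2 .
\]
Splitting $E=P_{\le1}E+P_{>1}E$ and using the Calder\'on--Zygmund and Sobolev inequalities, we have $\|\operatorname{osc}_{B(\cdot,r_0)}E\|_{(q_0)}+\|E\|_{(2q_0)}\lesssim\|\rho\|_{(q_0)}$. With \eqref{Gamma}, this gives $\|\Theta\rho(t)\|_{(q_0)}\le\Phi(m(t))$ for an increasing function $\Phi$.

Suppose a solution with bounded norm is given on $[0,T)$, where $T=0$ is allowed. Put $K=\Phi(m(T)+1)$. Consider all extensions of its density to $[0,T+(1+K)^{-1}]$ with $\|\rho(t)\|_{(q_0)}\le K$ for $t\ge T$. They form a convex, closed, bounded subset of $L^2_{t,x}$, which $\Theta$ maps into itself.

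If $\rho_n\rightharpoonup\rho$ in this set, the fields $E_n$ are uniformly bounded and log-Lipschitz, and their time integrals along any fixed continuous curve converge. By the Arzel\`a--Ascoli theorem and Osgood's uniqueness theorem, the forward characteristics $X_n$ converge pointwise. For a test function $\phi$,
\[
\int\phi\,(1+\Theta\rho_n(t))\,dx=\iint(\mu+f_0)\,\phi(X_n(t))\,dx\,dv ,
\]
and dominated convergence shows that $\Theta$ is weakly continuous. The Schauder--Tychonoff theorem gives a fixed point.

Finally, $\|f(t,\cdot,v)\|_3\lesssim\jb v^{-\min(a,5)}$ on compact time intervals. So $P_\lambda\rho$ is the uniform limit in $L^3$ of $P_\lambda\int\chi(v/L)f\,dv$ as $L\to\infty$. These functions are Lipschitz in time by \eqref{VP}.
\end{proof}

The last lemma is a variant of Loeper's uniqueness argument \cite{Loe}, adapted to a background of infinite mass.

\begin{lemma}[Uniqueness and weak continuity]\label{stab}
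Let $[f_0^n],[f_0]\le A$ and $f_0^n\to f_0$ in distributions. Let $f$ and $f^n$ be corresponding solutions on $[0,T]$ and on $[0,T_n]\subset[0,T]$, with densities uniformly bounded in $L^{3/2}\cap L^\infty$. Then $\sup_{t\le T_n}\|E^n(t)-E(t)\|_3\to0$. In particular, solutions are unique.
\end{lemma}
\begin{proof}
Let $(X,V)$ and $(X^n,V^n)$ be the forward flows, and let $d\omega=\jb v^{-\min(a,4)}dx\,dv$. The flows preserve Lebesgue measure and change $v$ by $O(1)$. So the images of $\omega$ under $X(t)$ and $X^n(t)$ have bounded densities. The difference $(X^n-X,V^n-V)$ is bounded, and its norm $\Delta_n(t)$ in $L^3(\omega)$ is finite because $E,E^n\in L^3$.

Let $r_n(t)$ be the image of $(f_0^n-f_0)\,dx\,dv$ under $X(t)$. Then $|r_n|\lesssim\jb x^{-a}$, and $r_n(t_n)\rightharpoonup0$ for every convergent sequence $t_n$. So $\nabla\Delta^{-1}r_n(t_n)$ tends to zero pointwise and is $O(\jb x^{-2})$. It follows that $\epsilon_n=\sup_{t\le T}\|\nabla\Delta^{-1}r_n(t)\|_3\to0$.

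We use the standard inequality $|\phi(x)-\phi(y)|\lesssim|x-y|(\mathcal M\nabla\phi(x)+\mathcal M\nabla\phi(y))$, where $\mathcal M$ is the Hardy--Littlewood maximal function. For a test function $\phi$,
\[
\int\phi\,(\rho^n-\rho)\,dx=\iint(\mu+f_0^n)\big(\phi(X^n)-\phi(X)\big)dx\,dv+\int\phi\,r_n\,dx
=O\big((\Delta_n+\epsilon_n)\|\nabla\phi\|_{3/2}\big).
\]
Hence $\|E^n-E\|_3\lesssim\Delta_n+\epsilon_n$. Since $\|\mathcal M\nabla E\|_{3j}\lesssim j$ for $j\ge2$, the same inequality and H\"older's inequality give $\|E(X^n)-E(X)\|_{L^3(\omega)}\lesssim j\Delta_n^{1-1/j}$. Choosing $j=2+|\log\Delta_n|$, we obtain
\[
\Delta_n(t)\lesssim\epsilon_n+\int_0^t\Delta_n\,(2+|\log\Delta_n|)\,ds .
\]
Osgood's lemma completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bed} J. Bedrossian, Nonlinear echoes and Landau damping with insufficient regularity, \emph{Tunis. J. Math.} 3 (2021), 121--205.
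\bibitem{BMM} J. Bedrossian, N. Masmoudi and C. Mouhot, Landau damping in finite regularity for unconfined systems with screened interactions, \emph{Comm. Pure Appl. Math.} 71 (2018), 537--576.
\bibitem{BGK} I. B. Bernstein, J. M. Greene and M. D. Kruskal, Exact nonlinear plasma oscillations, \emph{Phys. Rev.} 108 (1957), 546--550.
\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, Regularity of the moments of the solution of a transport equation, \emph{J. Funct. Anal.} 76 (1988), 110--125.
\bibitem{HNR} D. Han-Kwan, T. T. Nguyen and F. Rousset, Asymptotic stability of equilibria for screened Vlasov--Poisson systems via pointwise dispersive estimates, \emph{Ann. PDE} 7 (2021), Paper No. 18.
\bibitem{HNX} L. Huang, Q.-H. Nguyen and Y. Xu, Sharp estimates for screened Vlasov--Poisson system around Penrose-stable equilibria in $\R^d$, $d\ge3$, arXiv:2205.10261.
\bibitem{Iac} M. Iacobelli, A new perspective on Wasserstein distances for kinetic problems, \emph{Arch. Ration. Mech. Anal.} 244 (2022), 27--50.
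\bibitem{IN} A. D. Ionescu and Q.-H. Nguyen, Nonlinear Landau damping for the unconfined Vlasov--Poisson system in 2D, arXiv:2609.28251.
\bibitem{IPWW} A. D. Ionescu, B. Pausader, X. Wang and K. Widmayer, Nonlinear Landau damping for the Vlasov--Poisson system in $\R^3$: the Poisson equilibrium, \emph{Ann. PDE} 10 (2024); arXiv:2205.04540.
\bibitem{LZ} Z. Lin and C. Zeng, Small BGK waves and nonlinear Landau damping, \emph{Comm. Math. Phys.} 306 (2011), 291--331.
\bibitem{Loe} G. Loeper, Uniqueness of the solution to the Vlasov--Poisson system with bounded density, \emph{J. Math. Pures Appl.} 86 (2006), 68--79.
\bibitem{Mer} D. Merritt, Spherical stellar systems with spheroidal velocity distributions, \emph{Astron. J.} 90 (1985), 1027--1037.
\bibitem{MV} C. Mouhot and C. Villani, On Landau damping, \emph{Acta Math.} 207 (2011), 29--201.
\bibitem{NB} C. S. Ng and A. Bhattacharjee, Bernstein--Greene--Kruskal modes in a three-dimensional plasma, \emph{Phys. Rev. Lett.} 95 (2005), 245004.
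\bibitem{NWZ} Q.-H. Nguyen, D. Wei and Z. Zhang, A new proof of nonlinear Landau damping for the 3D Vlasov--Poisson system near Poisson equilibrium, arXiv preprint, November 2024.
\bibitem{Ng} T. T. Nguyen, Landau damping below survival threshold, arXiv:2412.18620.
\bibitem{WXX} Y. Wang, M. Xiao and H. Xiong, Nonlinear Landau damping for the two-species screened Vlasov--Poisson system with large initial distributions, arXiv:2603.16767.
\bibitem{Max} Nonlinear Landau damping near a Maxwellian for the Vlasov--Poisson system in $\R^3$, preprint, arXiv:2612.46605.
\end{thebibliography}
\end{document}
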